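\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zhat}{\widehat{\mathbb Z}}
\newcommand{\KK}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\grS}{\mathfrak S}
\newcommand{\calW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Two squares and powers of $2$]{On a problem of Romanoff type:\\ two squares and one or two powers of $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11B13, 11E25, 11N37}
\keywords{Sums of two squares, powers of two, exceptional sets, Wieferich primes}

\begin{abstract}
We show that almost all integers satisfying the necessary congruence conditions are the sum of two squares and a power of $2$, and that the integers so represented have a natural density between $0.499999$ and $1/2$. The integers that are not the sum of two squares and at most two powers of $2$ have upper density below $2\cdot 10^{-6}$, although $X^{1-o(1)}$ of them lie below $X$. This answers two questions of Platt and Trudgian.
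\end{abstract}
\maketitle

\section{Introduction}
The second moment method of Romanoff \cite{Rom} shows that many sumsets with a lacunary summand have positive lower density. It seldom reveals what the density is, or even whether it exists. The equation
\begin{equation}\label{1.1}
x_1^2+x_2^2+2^a=n\qquad (x_1,x_2,a\in \Z,\ a\ge 0)
\end{equation}
lies just beyond the point at which a variance estimate would decide the matter, for the mean and the standard deviation of its number of solutions both have order $\log n$. Platt and Trudgian \cite[Questions 1 and 2]{PT} asked for good estimates for the density of the integers represented by (\ref{1.1}), and for the density of those that are not the sum of two squares and at most two powers of $2$. We answer both questions by proving a local-global principle for almost all $n$.

Call a natural number $n$ \emph{admissible} when, to every modulus, the congruence corresponding to (\ref{1.1}) has solutions with $a$ arbitrarily large. Equivalently, the odd part of $n$ is congruent to $1$ modulo $4$, and the congruence
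\begin{equation}\label{1.2}
x_1^2+x_2^2+2^a\equiv n\pmod{M}
\end{equation}
is soluble for every odd $M$. For odd $M$, let $\eta_M$ be the proportion of the residue classes $n$ for which (\ref{1.2}) is insoluble, and put $\eta=\sup_M\eta_M$.

\begin{theorem}\label{theorem1.1}
Apart from a set of density zero, the natural numbers of the shape (\ref{1.1}) are precisely the admissible ones. They have natural density $\frac12(1-\eta)$, and $0\le \eta<2\cdot 10^{-6}$.
\end{theorem}

Write $E_2(X)$ for the number of natural numbers up to $X$ that are not the sum of two squares and at most two powers of $2$.

\begin{theorem}\label{theorem1.2}
One has
$$\bigl(\tfrac18\eta+o(1)\bigr)X\le E_2(X)\le (\eta+o(1))X.$$
Moreover, there is a constant $C>0$ such that, for large $X$,
$$E_2(X)\ge X\exp\bigl(-C\log X/(\log\log X)^{1/4}\bigr).$$
\end{theorem}

We do not decide whether $\eta$ is exactly zero, since this turns on the unknown distribution of Wieferich primes. Let $\calW$ be the set of primes $q\equiv 3\pmod 4$ with $q^2\mid 2^{q-1}-1$. For odd $q$, let $\ord(q)$ be the order of $2$ modulo $q$, and let $\ord^*(q)$ be the largest divisor of $\ord(q)$ having no prime factor congruent to $3$ modulo $4$. We show in \S6 that $\eta=0$ provided that
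\begin{equation}\label{1.3}
\sum_{q\in\calW}1/\ord^*(q)<1.
\end{equation}
The only known member of $\calW$ is $3511$, and it contributes $1/65$ to this sum. On the other hand, one would have $\eta>0$ if the orders of finitely many primes in $\calW$ were the moduli of a covering system.

Behind these conclusions lies an asymptotic formula whose exceptional set we can measure rather precisely. Let $R(n)$ be the number of solutions of (\ref{1.1}) with $(x_1,x_2)\ne(0,0)$. For odd $M$, define $\grS_M(n)$ to be the number of solutions of (\ref{1.2}) with $1\le x_1,x_2\le M$ and $1\le a\le \ord(M)$, divided by $M\ord(M)$. Put $\kappa(n)=2$ when the odd part of $n$ is congruent to $1$ modulo $4$, and $\kappa(n)=0$ otherwise. With $M(y)$ denoting the least common multiple of the odd numbers up to $y$, our truncated singular series is
$$\grS(n;X)=\kappa(n)\grS_{M(\sqrt{\log X})}(n).$$
For $\psi\ge 1$, let $E(X;\psi)$ count the natural numbers $n\le X$ for which
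\begin{equation}\label{1.4}
\Bigl|R(n)-\frac{\pi}{\log 2}\grS(n;X)\log n\Bigr|>\psi^{-1}\log X.
\end{equation}

\begin{theorem}\label{theorem1.3}
Let $\delta=1-(1+\log\log 2)/\log 2=0.086\ldots$. Then for each $\eps>0$, and uniformly for $\psi\ge 1$ and large $X$, one has
$$X(\log X)^{-\delta-\eps}\ll E(X;\psi)\ll \psi^2X(\log X)^{-\delta+\eps}.$$
\end{theorem}

It was known from work of Pan and Zhang \cite{PZ} that the integers (\ref{1.1}) have positive lower density (see also Radomskii \cite{Rad}). Platt and Trudgian \cite{PT} showed that at least one integer in $72$ is not represented, and Burns \cite{Bur} raised this proportion to about $12.1$ per cent. Crocker \cite{Cro} proved that $E_2(X)\gg \log X$, and a shorter proof is given in \cite{PT}, where it is asked whether this bound is close to the truth. Theorem \ref{theorem1.2} shows that it is not. The analogous lower bound $X^{1-o(1)}$ for a prime and two powers of $2$ is due to Pan \cite{Pan}. Wieferich primes play a comparable role in the problem of a squarefree number and a power of $2$, for which see Granville and Soundararajan \cite{GS} and Sun and Zhao \cite[\S6]{SZ}.

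The main analytic input is Chamizo's uniform estimate \cite{Cha} for correlations of the two squares function $r(m)$. We use it to evaluate the variance of $R(n)$ with the diagonal terms deleted. Positivity then allows us to discard the values of $r(m)$ exceeding $\log X$, after which the diagonal is small and may be restored. Truncations of this kind go back to Erd\H os's work on the multiplication table, where the same exponent $\delta$ arises (see \cite{For}). Theorem \ref{theorem1.3} is proved in this way in \S\S2--4. The singular series has no Euler product, and in \S5 we use a martingale argument, of a type familiar from branching processes, to show that it is almost always positive in the absence of a congruence obstruction. The obstructions are examined in \S6, and Theorem \ref{theorem1.2} is proved in \S7.

Throughout, $\eps$ is an arbitrarily small positive number on which implicit constants may depend. The letters $p$ and $\ell$ denote primes, and $v_p$ is the $p$-adic valuation. We take $X$ to be large and write $L=\log X$.

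\section{The singular series in mean}
Give $\KK=\prod_{p>2}\Z_p$ its Haar probability measure $\PP$, with expectation $\E$, and denote a typical element by $\nu=(\nu_p)$. We regard any function of odd period on $\Z$ as a function on $\KK$.

For odd $M$, let $M\rho_M(m)$ be the number of solutions of $x_1^2+x_2^2\equiv m$ modulo $M$. Let $\chi$ be the non-principal character modulo $4$, and let $c_q$ be Ramanujan's sum. The square of a primitive quadratic Gauss sum to an odd modulus $q$ is $\chi(q)q$, and so
\begin{equation}\label{2.1}
\rho_M(m)=\sum_{q\mid M}\chi(q)q^{-1}c_q(m).
\end{equation}
The function $\rho_M(m)$ is non-negative, is multiplicative in $M$, and has mean value $1$. Also $\grS_M(\nu)$ is the average of $\rho_M(\nu-2^a)$ over $a$ modulo $\ord(M)$. From (\ref{2.1}) we find that
\begin{equation}\label{2.2}
\rho_M(2\nu)=\rho_M(\nu)\quad\text{and}\quad \grS_M(2\nu)=\grS_M(\nu).
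\end{equation}
We put $V_M=\E\,\grS_M^2$ and
$$V=\frac{8}{\pi^2}\sum_{d\text{ odd}}\frac{1}{d\ord(d)}.$$

\begin{lemma}\label{lemma2.1}
The series $V$ converges, and for $y\ge 3$ one has
$$0\le V-V_{M(y)}\ll y^{-1/4}.$$
\end{lemma}

\begin{proof}
We begin with a classical argument for the convergence of Romanoff's series. Every odd $d$ with $\ord(d)\le t$ divides $\prod_{k\le t}(2^k-1)$, which is smaller than $2^{t^2}$. The bound $\sum_{d\mid m}1/d\ll\log\log 3m$ therefore shows that such $d$ have reciprocal sum $O(\log 2t)$. Hence $\sum_d d^{-1}\ord(d)^{-1/4}$ converges. We see also that
\begin{equation}\label{2.3}
\text{at most $t^2$ odd prime powers $u>1$ satisfy $\ord(u)\le t$.}
\end{equation}

By (\ref{2.1}) one has $\grS_M=\sum_{q\mid M}A_q$, where
$$A_q(\nu)=\frac{\chi(q)}{q\ord(q)}\sum_{a=1}^{\ord(q)}c_q(\nu-2^a).$$
The functions $A_q$ are mutually orthogonal, and
$$\E A_q^2=\frac1{q^2}\sum_{\substack{b=1\\(b,q)=1}}^q\Bigl|\frac1{\ord(q)}\sum_{a=1}^{\ord(q)}e^{2\pi i b2^a/q}\Bigr|^2 .$$
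On dropping the coprimality condition, we obtain $\E A_q^2\le (q\ord(q))^{-1}$. On expanding the square instead, we obtain
$$\E A_q^2=\frac{1}{q^2\ord(q)}\sum_{k=1}^{\ord(q)}c_q(2^k-1)=\frac1{q^2}\sum_{d\mid q}\frac{\mu(q/d)\,d}{\ord(d)}.$$
The sum of $\mu(k)k^{-2}$ over odd $k$ is $8/\pi^2$, so the sum of $\E A_q^2$ over all odd $q$ is $V$. Thus
$$0\le V-V_{M(y)}\le \sum_{\substack{q\text{ odd}\\ q\nmid M(y)}}\frac1{q\ord(q)}.$$
Each $q$ occurring here has the form $ud$, with $u>y$ a prime power, and then $\ord(q)\ge \ord(u)^{3/4}\ord(d)^{1/4}$. The sum over $d$ converges. By (\ref{2.3}) with $t=U^{1/3}$, the sum of $u^{-1}\ord(u)^{-3/4}$ over $U<u\le 2U$ is $O(U^{-1/4})$. The lemma follows by dyadic summation.
\end{proof}

\begin{lemma}\label{lemma2.2}
For each fixed natural number $k$ one has
$$\sum_{n\le X}\grS(n;X)^k\ll XL^\eps.$$
\end{lemma}

\begin{proof}
It follows from (\ref{2.1}) that $\rho_{p^j}(m)\le v_p(m)+1+1/p$, whence $\E\rho_{p^j}^k\le 1+O_k(1/p)$. With $M=M(\sqrt L)$, H\"older's inequality now gives
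$$\E\,\grS_M^k\le \E\rho_M^k\le \prod_{p\le \sqrt L}\bigl(1+O_k(1/p)\bigr)\ll L^\eps.$$
This suffices, because $\grS_M$ has period $M$ and $\log M\ll \sqrt L$.
\end{proof}

\section{Mean values involving sums of two squares}
In this section and the next we write $M=M(\sqrt L)$, so that $M\ll X^\eps$. We also put $K=\lfloor L/\log 2\rfloor+1$ and
$$G(n)=\pi K\grS(n;X).$$
For $m\ge1$, let $r(m)$ be the number of integral solutions of $x_1^2+x_2^2=m$, and set $r(m)=0$ for $m\le 0$. The indices $a$ and $b$ will run over $0,1,\ldots,K-1$. Then $R(n)=\sum_a r(n-2^a)$ for $n\le X$. Our first lemma concerns the large values of $r(m)$.

\begin{lemma}\label{lemma3.1}
One has
\begin{equation}\label{3.1}
\sum_{m\le X}r(m)^2\ll XL\quad\text{and}\quad \sum_{m\le X}r(m)\min\{r(m),L\}\ll XL^{1-\delta}.
\end{equation}
In addition, for each fixed $\xi$ with $0<\xi<1$,
\begin{equation}\label{3.2}
\card\{m\le X/2: r(m)>L^{1+\xi}\}\gg XL^{-1-\delta-3\xi}.
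\end{equation}
\end{lemma}

\begin{proof}
A non-negative multiplicative function $f$, bounded by the square of the divisor function, satisfies
$$\sum_{m\le X}f(m)\ll XL^{-1}\exp\Bigl(\sum_{p\le X}f(p)/p\Bigr)$$
(see \cite{Shi}). With $f=(r/4)^{1+\theta}$ and $0\le\theta\le1$, this gives
$$\sum_{m\le X}r(m)^{1+\theta}\ll XL^{2^\theta-1}.$$
The case $\theta=1$ is the first bound of (\ref{3.1}). For the second, use $\min\{r,L\}\le r^\theta L^{1-\theta}$ with $2^\theta=1/\log 2$, for which $2^\theta-\theta=1-\delta$.

Next put $\lambda=(1+\xi)/\log 2$ and $k=\lfloor\lambda\log L\rfloor$. Let $d$ be a product of $k$ distinct primes congruent to $1$ modulo $4$ from the interval $(k,X^{1/(3k)}]$. The reciprocals of the primes available have sum $H\sim\frac12\log L$. If $p\equiv1\pmod4$ and $X^{1/2}<p\le X/(2d)$, then $r(dp)=2^{k+3}>L^{1+\xi}$. The products $dp$ are distinct, and by Stirling's formula their number is
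$$\gg \frac XL\sum_d\frac1d\ge \frac XL\cdot\frac{(H-1)^k}{k!}=XL^{-1-g(\lambda)+o(1)},$$
where $g(\lambda)=\lambda\log(2\lambda)-\lambda$. One has $g(1/\log2)=\delta$, and $g'<3\log 2$ on $[1/\log 2,2/\log 2]$. Hence $g(\lambda)<\delta+3\xi$, and (\ref{3.2}) follows.
\end{proof}

We turn to the off-diagonal part of $R(n)^2$, namely
$$T(n)=\sum_{a\ne b}r(n-2^a)r(n-2^b).$$

\begin{lemma}\label{lemma3.2}
One has
$$\sum_{n\le X}T(n)\le 2\pi^2VK^2X+O(X).$$
\end{lemma}

\begin{proof}
We apply \cite[Theorem 1.1]{Cha}, with the admissible value $7/64$ for the exponent towards the Ramanujan conjecture. It shows that, uniformly for $1\le h\le X$, and with $k=v_2(h)$,
$$\sum_{m\le X}r(m)r(m+h)=8|2^{k+1}-3|\,\sigma(h/2^k)\frac Xh+O(X^{3/4}),$$
where $\sigma$ is the sum of divisors function. The main term is at most $16X\sum d^{-1}$, the sum being over the odd divisors of $h$. Take $h=|2^a-2^b|$. An odd number $d$ divides $h$ precisely when $\ord(d)\mid a-b$, and at most $K^2/\ord(d)$ pairs with $a\ne b$ have this property. Therefore
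$$\sum_{n\le X}T(n)\le 16K^2X\sum_{d\text{ odd}}\frac1{d\ord(d)}+O(K^2X^{3/4}),$$
as required.
\end{proof}

\begin{lemma}\label{lemma3.3}
Each of the sums $\sum_{n\le X}G(n)^2$ and $\sum_{n\le X}R(n)G(n)$ is equal to $2\pi^2V_MK^2X+O(XL)$.
\end{lemma}

\begin{proof}
By sorting $n$ according to the value of $v_2(n)$, one finds that
\begin{equation}\label{3.3}
\card\{n\le X:\ \kappa(n)=2,\ n\equiv c\ (\mathrm{mod}\ N)\}=\frac X{2N}+O(L)
\end{equation}
uniformly in $c$ and in odd $N$. The first assertion follows on taking $N=M$.

Now let $0\le Y\le X$. We count the lattice points in a disc separately in each residue class modulo $M$, and obtain
$$\sum_{\substack{m\le Y\\ m\equiv c\ (\mathrm{mod}\ M)}}r(m)=\pi YM^{-1}\rho_M(c)+O(M^2X^{1/2}).$$
By (\ref{2.2}), the quantity $\E\,\rho_M(\nu-2^a)\grS_M(\nu)$ is independent of $a$. Averaging over $a$ modulo $\ord(M)$ shows that it equals $V_M$. Consequently
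\begin{equation}\label{3.4}
\sum_{m\le Y}r(m)\grS_M(m+2^a)=\pi V_MY+O(X^{3/4}).
\end{equation}

Suppose that $a\ge1$. If $r(m)>0$ and $2^{a-1}\nmid m$, then $\kappa(m+2^a)=\kappa(m)=2$. If instead $m=2^{a-1}m_1$, then (\ref{2.2}) gives
$$r(m)\grS_M(m+2^a)=r(m_1)\grS_M(m_1+2),$$
and by (\ref{3.4}) such terms with $m\le X$ total $O(2^{-a}X+X^{3/4})$. We infer that
$$\sum_{m\le X-2^a}r(m)\grS(m+2^a;X)=2\pi V_MX+O(2^a+2^{-a}X+X^{3/4}).$$
This holds for $a=0$ as well, by (\ref{3.4}). Summing over $a$ and multiplying by $\pi K$ yields the second assertion.
\end{proof}

\section{The exceptional set for the asymptotic formula}
Since $\delta<1/8$, Lemmas \ref{lemma2.1}, \ref{lemma3.2} and \ref{lemma3.3} combine to give the one-sided estimate
\begin{equation}\label{4.1}
\sum_{n\le X}\bigl(T(n)-2R(n)G(n)+G(n)^2\bigr)\le O(XL^{2-\delta}).
\end{equation}
The summand here need not be positive, and our next task is to extract a square from it.

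Write $R=R^\flat+R^\sharp$, where $R^\flat(n)$ is the sum of those terms $r(n-2^a)$ that do not exceed $L$. Let $D(n)$ be the sum of the squares of these same terms. Also let $T^\sharp(n)$ be the part of $T(n)$ in which both factors exceed $L$. By (\ref{3.1}),
\begin{equation}\label{4.2}
\sum_{n\le X}D(n)\ll XL^{2-\delta}\quad\text{and}\quad \sum_{n\le X}R^\sharp(n)\ll XL^{1-\delta}.
\end{equation}

\begin{lemma}\label{lemma4.1}
One has
$$\sum_{n\le X}\bigl(R^\flat(n)-G(n)\bigr)^2+\sum_{n\le X}T^\sharp(n)\ll XL^{2-\delta+\eps}.$$
\end{lemma}

\begin{proof}
We have $T=(R^\flat)^2-D+2R^\flat R^\sharp+T^\sharp$. As $R^\flat R^\sharp\ge0$, it follows that
$$(R^\flat-G)^2+T^\sharp\le (T-2RG+G^2)+D+2R^\sharp G.$$
In view of (\ref{4.1}) and (\ref{4.2}), only the sum of $R^\sharp G$ needs attention. The integers with $G(n)\le L^{1+\eps}$ contribute $O(XL^{2-\delta+\eps})$ to it, by (\ref{4.2}). Lemma \ref{lemma2.2}, with $k$ large in terms of $\eps$, shows that the sum of $G(n)^2$ over the remaining $n\le X$ is $O(XL^{-3})$. By (\ref{3.1}) one has $\sum_{n\le X}R(n)^2\ll XL^3$, so Cauchy's inequality bounds their contribution by $O(X)$.
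\end{proof}

We now prove Theorem \ref{theorem1.3}. The main term in (\ref{1.4}) lies between $0$ and $G(n)$, and it differs from $G(n)$ by $O(\grS(n;X)\log(2X/n))$. By Cauchy's inequality and Lemma \ref{lemma2.2}, the squares of these differences have sum $O(XL^\eps)$. Moreover, $R^\sharp(n)$ either vanishes or exceeds $L$, so (\ref{4.2}) shows that $R(n)=R^\flat(n)$ with $O(XL^{-\delta})$ exceptions. Lemma \ref{lemma4.1} and Chebyshev's inequality therefore give $E(X;\psi)\ll \psi^2XL^{-\delta+\eps}$.

For the lower bound, fix $\xi$ with $0<\xi<1/10$, and let $N(n)$ be the number of indices $a$ for which $r(n-2^a)>L^{1+\xi}$. From (\ref{3.2}) we have
$$\sum_{n\le X}N(n)\gg XL^{-\delta-3\xi}.$$
On the other hand, $N\le R^\sharp/L$ and $N(N-1)\le T^\sharp/L^2$. Hence (\ref{4.2}) and Lemma \ref{lemma4.1} give
$$\sum_{n\le X}N(n)^2\ll XL^{-\delta+\xi}.$$
By Cauchy's inequality, there are $\gg XL^{-\delta-7\xi}$ integers $n\le X$ with $N(n)\ge1$, and each has $R(n)>L^{1+\xi}$. By Lemma \ref{lemma2.2}, all but $O(X/L)$ of them satisfy $G(n)\le\frac12L^{1+\xi}$, and hence also (\ref{1.4}). Since $\xi$ may be taken arbitrarily small, Theorem \ref{theorem1.3} follows.

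\section{Positivity of the singular series}
The average of $\grS_N$ over a residue class modulo a divisor $M$ of $N$ is the value of $\grS_M$ on that class. Thus the functions $\grS_{M(y)}$ form a martingale on $\KK$, bounded in mean square by Lemma \ref{lemma2.1}. They converge almost everywhere to
$$\grS_\infty(\nu)=\limsup_{y\to\infty}\grS_{M(y)}(\nu).$$
Let $\Omega$ be the set of $\nu\in\KK$ such that $\grS_M(\nu)=0$ for some odd $M$. Then $\PP(\Omega)=\eta$. We shall show that $\grS_\infty$ is positive almost everywhere outside $\Omega$.

For this we need a uniform variant of the convergence of Romanoff's series, related to Erd\H os's bound \cite{Erd} for the sum of the reciprocals of the divisors of $2^n-1$. Write $\ord_y(d)$ for the largest divisor of $\ord(d)$ whose prime factors all exceed $y$.

\begin{lemma}\label{lemma5.1}
There is an absolute constant $B$ such that, for all $y\ge3$,
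$$\sum_{\substack{d\ge 1\\ p\mid d\Rightarrow p>y}}\frac{\mu(d)^2}{d\ord_y(d)}\le B.$$
\end{lemma}

\begin{proof}
Let $t\ge1$ and $U\ge U_0=(ty)^{12}$. We count the primes $p\in(U,2U]$ with $\ord_y(p)\le t$. By (\ref{2.3}), at most $U^{2/3}$ of them have $\ord(p)\le U^{1/3}$. For the others, the largest divisor $s(p)$ of $p-1$ composed of primes up to $y$ exceeds $U^{1/3}/t\ge U^{1/4}$. Now
$$\sum_{p\le 2U}\log s(p)=\sum_{\ell\le y}\sum_{j\ge1}\pi(2U;\ell^j,1)\log\ell\ll \frac{U\log y}{\log U}+yU^{1/2}.$$
Here we have used the Brun--Titchmarsh inequality when $\ell^j\le U^{1/2}$, and the trivial bound $2U/\ell^j$ otherwise. The number of primes in question is therefore $O(U(\log y)(\log U)^{-2})$.

On summing over $U=2^iU_0$, we find that the primes $p>U_0$ with $\ord_y(p)\le t$ have reciprocal sum $O(1)$. By Mertens' theorem, it follows that
$$\sum_{\substack{\ord_y(d)\le t\\ p\mid d\Rightarrow p>y}}\frac{\mu(d)^2}{d}\le\prod_{\substack{p>y\\ \ord_y(p)\le t}}\Bigl(1+\frac1p\Bigr)\ll\frac{\log U_0}{\log y}\ll\log 2t.$$
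A dyadic decomposition according to the size of $\ord_y(d)$ completes the proof.
\end{proof}

It is convenient from now on to allow exponents $a=(a_\ell)$ in $\Zhat=\prod_\ell\Z_\ell$. For odd $p$, write $2=\zeta_pu_p$ in $\Z_p$, where $\zeta_p^{p-1}=1$ and $u_p\equiv1\pmod p$. The $p$-component of $2^a\in\KK$ is then $\zeta_p^au_p^{a_p}$. The first factor depends only on $a$ modulo $p-1$, and hence only on the components $a_\ell$ with $\ell<p$. As for the second, one has
\begin{equation}\label{5.1}
v_p(u_p^c-1)=v_p(2^{p-1}-1)+v_p(c)\qquad(c\in\Z_p).
\end{equation}
Say that $a$ is \emph{good at $p$} for $\nu$ when $\nu_p-2^a$ is a sum of two squares in $\Z_p$. This always holds when $p\equiv1\pmod4$. When $p\equiv 3\pmod 4$, it holds precisely when $\nu_p-2^a$ is zero or has even valuation. By compactness, one has $\nu\notin\Omega$ if and only if some $a\in\Zhat$ is good at every odd prime.

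\begin{lemma}\label{lemma5.2}
One has $\grS_\infty(\nu)>0$ for almost all $\nu\in\KK\setminus\Omega$.
\end{lemma}

\begin{proof}
Let $y\ge3$, and fix components $\nu_p$ $(2<p\le y)$ for which some $\alpha\in\Zhat$ is good at every odd $p\le y$. We claim that, with the remaining components chosen at random, the event $\grS_\infty>0$ has probability at least $1/(4B)$.

We may suppose that $\nu_p\ne2^\alpha$ for each odd $p\le y$. Indeed, if equality holds at $p$, then we add $p^j$ to the component $\alpha_p$, where $p^j>y$ and $j+v_p(2^{p-1}-1)$ is even. This does not alter $2^\alpha$ at the other odd primes up to $y$. By (\ref{5.1}), it makes the valuation of $\nu_p-2^\alpha$ finite and even.

Put
$$M_0=\prod_{2<p\le y}p^{1+v_p(\nu_p-2^\alpha)},\qquad t=\ord(M_0),\qquad c=\rho_{M_0}(\nu-2^\alpha).$$
Then $c>0$, and no prime factor of $t$ exceeds $y$. For a large integer $z$, write $M(z)=M_1N$, where $M_1$ is composed of primes up to $y$ and $N$ of primes exceeding $y$. Since $c_{p^i}(m)=0$ for $i>v_p(m)+1$, we see from (\ref{2.1}) that $\rho_{M_1}(\nu-2^a)=c$ whenever $a\equiv\alpha\pmod t$. Consequently
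$$\grS_{M(z)}(\nu)\ge ct^{-1}F_z(\nu),$$
where $F_z(\nu)$ is the average of $\rho_N(\nu-2^a)$ over $a\in\alpha+t\Zhat$.

Plainly $\E F_z=1$. Also, by (\ref{2.1}) and orthogonality,
$$\E\,\rho_{p^j}(\nu)\rho_{p^j}(\nu+h)=\sum_{i=0}^jp^{-2i}c_{p^i}(h).$$
This is at most $1$ when $p\nmid h$, and at most $1+1/p$ in any case. Now choose $a$ and $b$ independently and uniformly from $\alpha+t\Zhat$. The probability that $d\mid 2^a-2^b$ is at most $1/\ord_y(d)$, because $\ord_y(d)$ is coprime to $t$. Lemma \ref{lemma5.1} therefore gives
$$\E F_z^2\le\sum_{d\mid N}\frac{\mu(d)^2}{d\ord_y(d)}\le B.$$
By Cauchy's inequality, $F_z\ge\frac12$ with probability at least $1/(4B)$. The probability that this occurs for infinitely many $z$ is then also at least $1/(4B)$, and the claim follows.

The claim applies for every $y$ when $\nu\notin\Omega$. By L\'evy's zero-one law, the conditional probability of the event $\grS_\infty>0$, given $(\nu_p)_{p\le y}$, tends almost everywhere to the indicator of that event as $y\to\infty$. This indicator is thus positive for almost all $\nu\notin\Omega$.
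\end{proof}

We can now prove Theorem \ref{theorem1.1}, apart from the numerical bound for $\eta$. Let $\mathcal A$ be the set of admissible numbers, and let $\mathcal S$ be the set of natural numbers of the shape (\ref{1.1}). By (\ref{3.3}), the upper density of $\mathcal A$ is at most $\frac12(1-\eta)$.

Next, any $n\in\mathcal S\setminus\mathcal A$ has $\kappa(n)=0$. Every representation of such an $n$ has $a\le v_2(n)+1$, for otherwise the odd part of $n-2^a$ would be congruent to $3$ modulo $4$. So for any fixed $j$, either $2^j\mid n$, or else $n-2^a$ is a sum of two squares for some $a\le j$. Sums of two squares have density zero, and hence so does $\mathcal S\setminus\mathcal A$.

Finally, fix $\tau$ with $0<\tau<1$, and put $M=M(\sqrt L)$. By (\ref{3.3}), the number of $n\le X$ with $\grS(n;X)>2\tau$ is
$$\tfrac12X\,\PP(\grS_M>\tau)+o(X).$$
Theorem \ref{theorem1.3}, with $\psi=1/\tau$, shows that all but $o(X)$ of these integers lie in $\mathcal S$. By Fatou's lemma, the lower density of $\mathcal S$ is thus at least $\frac12\PP(\grS_\infty>\tau)$. On letting $\tau\to0$ and applying Lemma \ref{lemma5.2}, we see that it is at least $\frac12(1-\eta)$. It follows that $\mathcal S$, $\mathcal A$ and $\mathcal S\cap\mathcal A$ all have natural density $\frac12(1-\eta)$.

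\section{The local obstructions}
Let $p\equiv3\pmod4$ be a prime outside $\calW$, and suppose that $\nu_p$ is a unit. By (\ref{5.1}), the element $u_p$ generates $1+p\Z_p$ topologically. There is therefore a unique $\lambda_p\in\Z_p$, depending only on $\nu_p$, for which $\nu_pu_p^{-\lambda_p}$ is a root of unity. Moreover,
\begin{equation}\label{6.1}
v_p(\nu_p-2^a)=1+v_p(a_p-\lambda_p)\quad\text{whenever}\quad 2^a\equiv\nu_p\pmod p.
\end{equation}
So $a$ can be made good at $p$ by adjusting $a_p$ alone. If $\nu_p$ is not a unit, then every $a$ is good at $p$.

This already justifies the remarks surrounding (\ref{1.3}). Given $\nu$, set $a_p=\lambda_p$ wherever $\lambda_p$ has been defined, and choose the other components of $a$ independently and uniformly. Then $a$ is good at every odd prime outside $\calW$. For $q\in\calW$, the probability that $q\mid\nu_q-2^a$ is at most $1/\ord^*(q)$. Hence (\ref{1.3}) implies that $\Omega$ is empty. In the other direction, suppose that finitely many classes $b_q$ modulo $\ord(q)$, with distinct $q\in\calW$, cover $\Z$. Since $\ord(q^2)=\ord(q)$, the conditions $\nu_q\equiv2^{b_q}+q\pmod{q^2}$ force $\nu\in\Omega$, and then $\eta>0$.

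For an unconditional bound we use the computation of Dorais and Klyve \cite{DK}, according to which $1093$ and $3511$ are the only Wieferich primes below $Y=6.7\cdot10^{15}$. Every member of $\calW'=\calW\setminus\{3511\}$ thus exceeds $Y$. We note that $\ord(3511)=1755=3^3\cdot5\cdot13$. The device of building a measure on the exponents one prime at a time is borrowed from the study of covering systems \cite{BBMST, Hou}.

\begin{lemma}\label{lemma6.1}
One has $\eta<2\cdot10^{-6}$.
\end{lemma}

\begin{proof}
Choose $\nu\in\KK$ at random. Then choose $a_2,a_3,a_5,\ldots$ in turn, each $a_p$ being uniform in $\Z_p$ except in the following two situations.
\begin{enumerate}
\item[(i)] If $p\equiv3\pmod4$ and $p\notin\calW$, and the earlier components are such that $2^a\equiv\nu_p\pmod p$, then $a_p$ is uniform subject to $v_p(a_p-\lambda_p)=1$.
\item[(ii)] If $p=13$ and $\nu_{3511}\equiv2^c\pmod{3511}$ for some $c$, then $a_{13}$ is uniform subject to $a_{13}\not\equiv c\pmod{13}$.
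\end{enumerate}
By (\ref{6.1}), the resulting $a$ is good at every odd prime outside $\calW'$. Let $b$ be constructed in the same way from the same $\nu$, with independent choices. The pair $(a,b)$ is independent of $(\nu_q)_{q\in\calW'}$.

We first bound the probability that a given natural number $m$ divides $a-b$. Condition on $\nu_{3511}$, and on the components of $\nu$, $a$ and $b$ at the primes below $p$. Suppose that $p\equiv3\pmod4$ and $p\notin\calW$. Then $\nu_p$ is still uniform, so rule (i) applies to both $a$ and $b$ with probability at most $1/p$. In that event $a_p$ is uniform on a set of measure $(p-1)/p^2$, and $p^j\mid a_p-b_p$ with probability at most $p^{2-j}/(p-1)$. Otherwise this last probability is $p^{-j}$. In total it is at most $k_pp^{-j}$, where
$$k_p=2+\frac1{p(p-1)}.$$
The same bound holds with $k_{13}=13/12$, and with $k_p=1$ at all the remaining primes. One has $k_p\le p^{1/4}$ unless $p\in\{3,7,11\}$, and $k_3k_7k_{11}<2.3\cdot231^{1/4}$. Hence
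\begin{equation}\label{6.2}
\PP(m\mid a-b)\le2.3\,m^{-3/4}.
\end{equation}

Now let $M$ be odd, and let $Q$ be the product of the primes of $\calW'$ that divide $M$. Define $F(\nu)$ to be $Q/\varphi(Q)$ times the conditional probability, given $\nu$, that $\nu-2^a$ is coprime to $Q$. If $\grS_M(\nu)=0$, then $F(\nu)=0$. On averaging first over the components $\nu_q$ with $q\mid Q$, we find that $\E F=1$ and
$$\E F^2\le\E\prod_{\substack{q\mid Q\text{ prime}\\ \ord(q)\mid a-b}}\Bigl(1+\frac1{q-1}\Bigr)=\sum_{d\mid Q}\frac{\PP(\ord(d)\mid a-b)}{\varphi(d)}.$$
Chebyshev's inequality and (\ref{6.2}) now give
\begin{equation}\label{6.3}
\eta_M\le\E F^2-1\le 2.3\cdot\frac34\int_0^\infty H(t)t^{-7/4}\,{\rm d}t,
\end{equation}
where $H(t)$ is the sum of $1/\varphi(d)$ over the divisors $d>1$ of $Q$ with $\ord(d)\le t$.

Let $q_1<\ldots<q_J$ be the primes of $\calW'$ with $\ord(q)\le t$. Each $q_j^2$ exceeds $2^{104}$ and divides some $2^k-1$ with $k\le t$. Thus $104J\le t(t+1)/2$, and $J=0$ unless $t>104$. It follows that $J\le t^2/200$. Since $4\mid Y$, we also have $q_j\ge Y+4j-1$. By the convexity of $1/x$,
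$$\sum_{j=1}^J\frac1{q_j-1}\le\frac14\log\Bigl(1+\frac{4J}Y\Bigr).$$
Writing $u=t(50Y)^{-1/2}$, we deduce that
$$H(t)\le(1+u^2)^{1/4}-1\le\min\{u^2/4,\,u^{1/2}\}.$$
Moreover,
$$\int_0^2\tfrac14u^{1/4}\,{\rm d}u+\int_2^\infty u^{-5/4}\,{\rm d}u<4.$$
So (\ref{6.3}) yields $\eta_M\le6.9\,(50Y)^{-3/8}<1.9\cdot10^{-6}$, uniformly in $M$.
\end{proof}

With this lemma, the proof of Theorem \ref{theorem1.1} is complete.

\section{Two powers of $2$}
We begin with the upper bound in Theorem \ref{theorem1.2}. By Theorem \ref{theorem1.1}, the integers with $\kappa(n)=2$ that are not of the shape (\ref{1.1}) have density $\eta/2$. An integer with $\kappa(n)=0$ has the form $n=2^j(4k+3)$, and we associate with it
$$n^*=n-2^{j+1}=2^j(4k+1).$$
The map $n\mapsto n^*$ is injective, with $n^*<n$ and $\kappa(n^*)=2$. If $n^*$ has the shape (\ref{1.1}), then $n$ is the sum of two squares and two powers of $2$. Hence $E_2(X)\le(\eta+o(1))X$.

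For the lower bounds we take $n\equiv7\pmod8$, and write $m=n-2$. Suppose that $n-s$ is a sum of two squares, where $s$ is a sum of at most two powers of $2$. Then $s$ is congruent to $2$, $3$, $5$, $6$ or $7$ modulo $8$, and so $s$ is $2$, $5$ or of the form $2+2^a$. Consequently, an integer $n\le X$ of this kind is counted by $E_2(X)$ unless $m-c$ is a sum of two squares for some $c$ in the set
$$\mathcal C=\{0,3\}\cup\{2^a:\ a\ge 0,\ 2^a\le X\}.$$
The values $c=0$ and $c=3$ account for $o(X)$ integers. The other values are excluded when $\grS_M(m)=0$. Thus $E_2(X)\ge(\eta_M/8+o(1))X$ for every odd $M$, which gives the first lower bound.

It remains to construct a residue class of $m$, to a small odd modulus, on which every $m-c$ with $c\in\mathcal C$ is exactly divisible by a prime congruent to $3$ modulo $4$. As in work of Tao \cite{Tao} and Pan \cite{Pan}, we make use of prime factors of Mersenne numbers.

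For each odd prime $\ell\le L^{1/4}$, the number $2^\ell-1$ has a prime factor $p_\ell\equiv3\pmod4$. Since $\ord(p_\ell)=\ell$, these primes are distinct. Since this order is odd, $2$ is a square modulo $p_\ell$, and so $p_\ell\equiv7\pmod8$. Choose $m$ modulo $p_\ell^2$ uniformly from the $\ell p_\ell$ classes that are congruent to a power of $2$ modulo $p_\ell$. For any given $a$, the probability that $p_\ell\,\|\,m-2^a$ is
$$(1-1/p_\ell)/\ell\ge \ell^{-1}-\ell^{-2}.$$
Next, for each prime $p\equiv3\pmod8$ with $p\le L^{1/2}$, choose $m$ modulo $p^2$ uniformly. Then $p\,\|\,m-2^a$ with probability $p^{-1}-p^{-2}$.

We make all of these choices independently. By Mertens' theorem for arithmetic progressions, a given $a$ escapes all of the above primes with probability $O((\log L)^{-5/4})$. For some choice of classes, therefore, only $O(L(\log L)^{-5/4})$ elements of $\mathcal C$ remain to be treated. There are $\gg L/\log L$ primes $p\equiv3\pmod8$ with $L^{1/2}<p\le L$. We assign a different one to each remaining $c$, and impose the condition $m\equiv c+p\pmod{p^2}$.

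Together with $n\equiv7\pmod8$, these conditions define a residue class to a modulus $Q$ satisfying
$$\log Q\ll\sum_{\ell\le L^{1/4}}\ell+L^{1/2}+L(\log L)^{-1/4}\ll L(\log L)^{-1/4}.$$
Every natural number $n\le X$ in this class is counted by $E_2(X)$. Hence $E_2(X)\ge X/Q-1$, and Theorem \ref{theorem1.2} follows.

\end{document}
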